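\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\E{\mathcal E}
\def\W{\mathcal W}
\def\N{\mathcal N}
\def\P{\mathcal P}
\def\e{\epsilon}
\def\a{\alpha}
\def\Id{\mathrm{Id}}
\def\Hol{\text{H\"older}}

\begin{document}
\title[Sharp regularity of conjugacies]{Sharp regularity of conjugacies to hyperbolic toral automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H$ be a topological conjugacy between a $C^\infty$ Anosov diffeomorphism $f$ and an arbitrary hyperbolic toral automorphism $A$, with no closeness assumption. We prove that if $H$ or $H^{-1}$ is in $W^{1,1}$, then $H$ is a $C^{1+\Hol}$ diffeomorphism, and either it is $C^\infty$ or its exact H\"older exponent lies in an explicit finite set determined by $A$. Every value in this set occurs. The set is empty for irreducible $A$. In this case we also prove that a $C^1$ conjugacy to a $C^r$ diffeomorphism is $C^{r-\e}$ for every $r>1$, as conjectured by Gogolev.
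\end{abstract}

\maketitle

\section{Introduction and global rigidity results}

A matrix $A\in GL(N,\Z)$ without eigenvalues of modulus one defines a {\em hyperbolic automorphism} of the torus $\T^N=\R^N/\Z^N$. By the theorems of Franks and Manning, every Anosov diffeomorphism $f$ of $\T^N$ is topologically conjugate to such an automorphism:
\begin{equation}\label{conj}
A\circ H=H\circ f
\end{equation}
for a homeomorphism $H$, called a {\em conjugacy}. Both $H$ and $H^{-1}$ are H\"older continuous \cite{KH}, and typically neither is differentiable. We ask how little regularity of $H$ forces it to be smooth, and what its regularity can be otherwise.

De la Llave \cite{L92} showed that the conjugacy is $C^\infty$ once it has sufficiently many derivatives. He also constructed analytic perturbations of product automorphisms for which $H$ has any prescribed finite number of derivatives. For {\em irreducible} $A$, that is, when the characteristic polynomial is irreducible over $\Q$, Gogolev \cite{G08} conjectured that a $C^1$ conjugacy is almost as regular as $f$. He obtained such a bootstrap on $\T^3$ in \cite{G17}.

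Kalinin, Sadovskaya, and Wang \cite{KSW23} considered conjugacies such that $H$ or $H^{-1}$ is in the Sobolev space $W^{1,q}$ with $q>N$. They proved that $H$ is $C^{1+\Hol}$ if $f$ is $C^1$ close to $A$, and that $H$ is $C^\infty$ if, in addition, $A$ is weakly irreducible and $f$ is $C^\infty$ and close to $A$ in a high norm. Their argument allows $W^{1,1}$ under extra hypotheses, including invertibility of the weak derivative. In \cite{KSW24} they showed that a $C^1$ conjugacy between a $C^\infty$ diffeomorphism and a {\em very weakly irreducible} $A$ is $C^\infty$, without closeness. The Sobolev version of that result still requires $q>N$ and $C^1$ closeness. In a related direction, $C^{1+\Hol}$ regularity of $H$ was deduced from periodic data in \cite{GKS,DG,KS26,W26}.

In this paper we remove the closeness assumption, lower the integrability to $q=1$, and find all possible exponents of regularity for every $A$. We also prove the bootstrap in finite smoothness.

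\begin{theorem}\label{weak}
Let $A$ be a hyperbolic automorphism of $\T^N$, let $f$ be a $C^\infty$ Anosov diffeomorphism of $\T^N$, and let $H$ be a conjugacy between them. If $H$ or $H^{-1}$ is in $W^{1,1}(\T^N)$, then $H$ is a $C^{1+\Hol}$ diffeomorphism.
\end{theorem}

\begin{remark}
The space $W^{1,1}$ cannot be replaced by $BV$. On $\T^2$ the map $H^{-1}$ sends stable and unstable unit segments injectively onto arcs of bounded length, so it has bounded variation for {\em every} $f$.
\end{remark}

To describe higher regularity, let $\chi_1<\dots<\chi_L$ be the logarithms of the moduli of the eigenvalues of $A$. For an irreducible over $\Q$ factor $p$ of the characteristic polynomial, let $\chi^+(p)>0$ and $\chi^-(p)<0$ be the largest and the smallest logarithm of the modulus of a root of $p$. We set
$$
\Sigma(A)=\Big\{\frac{\chi_i}{\chi^{\pm}(p)}:\ \text{all $i$, all $p$, both signs}\Big\}\cap(1,\infty),
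\qquad \sigma(A)=\max\big(\Sigma(A)\cup\{1\}\big).
$$
The set $\Sigma(A)$ is empty exactly when $\chi^+(p)=\chi_L$ and $\chi^-(p)=\chi_1$ for all $p$. This is the definition of very weak irreducibility in \cite{KSW24}, and it holds for all irreducible and weakly irreducible $A$. We denote by
$$s(H)=\sup\,\{s:\ H\in C^s\}$$
the exact H\"older exponent of $H$, and by $W^{s,1}$ the Sobolev--Slobodeckij space of order $s$.

\begin{theorem}\label{boot}
Let $A$ be a hyperbolic automorphism of $\T^N$ and let $f$ be a $C^r$ diffeomorphism, $1<r\le\infty$, conjugate to $A$ by a $C^1$ diffeomorphism $H$.
\begin{itemize}
\item[(i)] If $s(H)<r$, then $s(H)\in\Sigma(A)$, and neither $H$ nor $H^{-1}$ is in $W^{s(H),1}$.
\item[(ii)] If $s(H)\ge r$ and $r$ is neither an integer nor a ratio $\chi_i/\chi_j$, then $H$ is $C^r$.
\end{itemize}
\end{theorem}

Together with examples of de la Llave's type, these theorems give our main result.

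\begin{theorem}\label{main}
Let $A$ be any hyperbolic automorphism of $\T^N$.
\begin{itemize}
\item[(i)] Let $H$ be a conjugacy between $A$ and a $C^\infty$ Anosov diffeomorphism. If $H$ or $H^{-1}$ is in $W^{1,1}$, then $s(H)\in\Sigma(A)\cup\{\infty\}$. If $H$ or $H^{-1}$ is in $W^{\sigma(A),1}$, then $H$ is a $C^\infty$ diffeomorphism.
\item[(ii)] Every element of $\Sigma(A)$ equals $s(H)$ for some arbitrarily small analytic perturbation of $A$.
\item[(iii)] For every $0<s<\sigma(A)$ there are arbitrarily small analytic perturbations of $A$ for which $H$ and $H^{-1}$ are $C^s$, but $H$ is not a $C^\infty$ diffeomorphism.
\end{itemize}
\end{theorem}

For example, let $A$ be a product of two automorphisms of $\T^2$ with expanding eigenvalues $1<\lambda<\mu$. Then the exponent $\ln\mu/\ln\lambda$ of de la Llave's example is the only finite value of $s(H)$ for a weakly differentiable conjugacy. When $\Sigma(A)$ is empty we obtain the following.

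\begin{corollary}\label{irred}
Let $A$ be a very weakly irreducible hyperbolic automorphism.
\begin{itemize}
\item[(i)] A conjugacy $H$ between $A$ and a $C^\infty$ Anosov diffeomorphism is a $C^\infty$ diffeomorphism if and only if $H$ or $H^{-1}$ is in $W^{1,1}$.
\item[(ii)] If a $C^r$ diffeomorphism, $r>1$, is conjugate to $A$ by a $C^1$ diffeomorphism $H$, then $H$ is $C^{r-\e}$ for every $\e>0$.
\end{itemize}
\end{corollary}

By Theorem \ref{main}(ii), both statements fail for every other $A$. Part (ii) is Gogolev's conjecture for conjugacies to an automorphism. It upgrades to $C^{r-\e}$ the $C^{1+\Hol}$ conclusions of the periodic data results cited above. In particular, combined with the recent preprint \cite{W26}, it shows that a $C^r$ Anosov diffeomorphism, $r\ge2$, with the same periodic data as its irreducible linearization is $C^{r-\e}$ conjugate to it.

We note one limitation. The proof of Theorem \ref{weak} uses many derivatives of $f$, and we do not know whether it holds for all $C^{1+\Hol}$ Anosov diffeomorphisms. For $C^{1+\Hol}$ maps close to $A$ one has the $W^{1,q}$ theorem of \cite{KSW23}.

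We now outline the proofs. Far from $A$ there is no a priori dominated splitting for $Df$ inside the unstable bundle. Moreover, a $W^{1,1}$ homeomorphism can have zero Jacobian almost everywhere. We rescale $H$ at a Lebesgue point of its derivative, in the spirit of classical rigidity arguments such as \cite{SS}, and find one unstable leaf on which $H$ turns a translation flow into a smooth flow. An inequality of Lasota--Yorke type spreads this property to all leaves. We then pass to the quotient by these flows and repeat. This puts $Df$ in triangular form, after which the cocycle theorem of \cite{KSW23} applies.

For Theorem \ref{boot} we use neither invariant foliations nor a KAM iteration. We multiply the high frequencies of $H^{-1}$ by the inverse of its derivative, using Bony's paraproduct \cite{B}. The result solves a {\em linear} equation over $A$ whose right side is more regular than $H$. A similar use of paraproducts in KAM theory appears in \cite{AS}. The obstructions to solving the linear equation are sums of Fourier coefficients along dual orbits, as in \cite{DK,KSW23}, and as in \cite{KSW24} we use both the forward and the backward series for the solution.

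Section \ref{cocycle} states the results on the derivative cocycle which imply Theorem \ref{weak}, and Section \ref{basic} collects notations and standard facts. The cocycle results are proved in Sections \ref{pf red} and \ref{pf cont}. In Section \ref{linearized} we derive and solve the linearized equation, and in Section \ref{pf main} we prove Theorems \ref{boot} and \ref{main}.

\section{Results on the derivative cocycle}\label{cocycle}

Let $f$ be conjugate to $A$ by $H$. We say that $Df$ is {\em almost reducible} if there is a matrix $A'$ with the same eigenvalues as $A$, counted with multiplicities, such that for each $\e>0$ some continuous $C:\T^N\to GL(N,\R)$ satisfies
$$\|C(fx)\,D_xf\,C(x)^{-1}-A'\|<\e\quad\text{for all }x\in\T^N.$$
Theorem \ref{weak} is the combination of the next two statements.

\begin{theorem}\label{red}
Under the assumptions of Theorem \ref{weak}, $Df$ is almost reducible.
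\end{theorem}

\begin{theorem}\label{cont}
Let $f$ be a $C^{1+\Hol}$ Anosov diffeomorphism conjugate to $A$ by $H$. If $Df$ is almost reducible and $H$ or $H^{-1}$ is in $W^{1,1}$, then $H$ is a $C^{1+\Hol}$ diffeomorphism.
\end{theorem}

Theorem \ref{cont} relies on the following special case of \cite[Theorem 2.1]{KSW23}.

\begin{theorem}[Kalinin, Sadovskaya, Wang]\label{KSW}
Let $T$ be a transitive $C^{1+\Hol}$ Anosov diffeomorphism and let $\mu$ be an ergodic invariant measure with full support and local product structure. Consider two H\"older $GL(d,\R)$-valued cocycles over $T$, each having a single Lyapunov exponent at every periodic orbit. Then every $\mu$-measurable conjugacy between them agrees almost everywhere with a H\"older continuous conjugacy.
\end{theorem}

\section{Basic notations and facts}\label{basic}

Throughout, $G=H^{-1}$. We use the same letter for a map of $\T^N$ and its lift to $\R^N$. The letter $K$ denotes constants that may change from line to line.

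\subsection{Invariant subspaces}
Let $\R^N=E^1\oplus\dots\oplus E^L$, where $E^i$ is the sum of the generalized eigenspaces of $A$ for the eigenvalues of modulus $e^{\chi_i}$. Let $A_i=A|_{E^i}$, and let $E^u$ be the unstable subspace. The Jordan form shows that for an invertible matrix $M$ and a vector $v\ne0$,
\begin{equation}\label{jordan}
|M^kv|\asymp k^a\rho^k\quad\text{for } k\ge1,
\end{equation}
where $a\ge 0$ is an integer and $\rho$ is the largest modulus of a root of the minimal polynomial of $v$. Also, all limit points of $M^kv/|M^kv|$ lie in the sum of the genuine complex eigenspaces for the eigenvalues of modulus $\rho$.

\begin{lemma}\label{const}
Let $T$ be a mixing transformation of a probability space and let $V(x)$ be a measurable family of subspaces of $\R^N$ with $V(Tx)=AV(x)$. Then $V(x)$ is constant almost everywhere.
\end{lemma}

\begin{proof}
The dimension of $V(x)$ is constant. Passing to an exterior power $M$ of $A$, we may assume that $V(x)$ is a line. By Poincar\'e recurrence, almost every $V(x)$ is recurrent under $M$. Hence it lies in the sum of the eigenspaces for the eigenvalues of one modulus, and by ergodicity this modulus does not depend on $x$. On the projectivization of this sum $M$ is an isometry of a suitable metric. So the distance between $V(x)$ and $V(x')$ is $T\times T$-invariant, and hence constant. It is arbitrarily small on sets of positive measure, so it is zero.
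\end{proof}

\begin{corollary}\label{DG}
If $f$ is $C^1$ and $G\in W^{1,1}$, then $DG$ is invertible almost everywhere.
\end{corollary}

\begin{proof}
We have $DG(Ax)\,A=Df(Gx)\,DG(x)$ almost everywhere, so $\ker DG$ is constant by Lemma \ref{const}. If it contained $v\ne0$, then $G$ would be constant along lines parallel to $v$.
\end{proof}

\subsection{H\"older and Sobolev spaces}
Let $\P$ be the class of Schwartz functions $\psi$ on $\R^N$ for which $m_\psi(\xi)=\int e^{2\pi i\xi\cdot y}\psi(y)\,dy$ has compact support in $\R^N\setminus\{0\}$. This class is invariant under linear changes of variables. For $\delta>0$ we set
$$\Delta^\psi_\delta u(x)=\int u(x+\delta y)\,\psi(y)\,dy .$$
This operator annihilates polynomials, so it takes the lift of a torus map to a periodic function. For periodic $u$, it multiplies the Fourier coefficient $\hat u(n)$ by $m_\psi(\delta n)$. We use the following standard facts about continuous periodic functions, see \cite{T}. All asymptotics are as $\delta\to0$.
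\begin{itemize}
\item[(F1)] For non-integer $s>0$, $u\in C^s$ if and only if $\|\Delta_\delta^\psi u\|_{C^0}=O(\delta^s)$ for every $\psi\in\P$.
\item[(F2)] If $u\in W^{s,1}$, $s>0$, then $\|\Delta_\delta^\psi u\|_{L^1}=o(\delta^s)$ for every $\psi\in\P$.
\item[(F3)] Let $s>0$ be a non-integer, let $m>s$ be an integer, and let $\nabla_y$ be the $m$-th power of the operator $u\mapsto u(\cdot+y)-u$. If $u\in C^s$, then $\|\nabla_yu\|_{C^0}\le K|y|^s$ for all $y\in \R^N$. Conversely, if this bound holds for all multiples $y$ of the vectors of some basis, then $u\in C^s$.
\end{itemize}
Here (F2) follows from the embedding $W^{s,1}\subset B^s_{1,\infty}$ and the density of smooth functions in $W^{s,1}$. The converse in (F3) follows from (F1): for a basis $e_j$ and small $c$, a partition of unity gives $m_\psi(\xi)=\sum_j m_{\psi_j}(\xi)(e^{2\pi i c\,\xi\cdot e_j}-1)^m$ with $\psi_j\in\P$.

\section{Proof of Theorem \ref{red}}\label{pf red}

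Let $\E^u$ and $\W^u$ be the unstable bundle and foliation of $f$. The leaves are $C^\infty$ and vary continuously in the $C^\infty$ topology. The conjugacy maps $\W^u(x)$ onto $H(x)+E^u$, so for $y\in\W^u(x)$ we regard $H(y)-H(x)$ as a vector in $E^u$. We fix a Riemannian metric with $\|Df^{-1}|_{\E^u}\|<\nu<1$.

We call an $A$-invariant subspace $V\subset E^u$ {\em regular} if the sets $G(z+V)$ are smooth submanifolds of the unstable leaves, and their tangent spaces form a subbundle $\E_V\subset\E^u$ which is continuous on $\T^N$ together with its derivatives of all orders along $\W^u$. Such a bundle is $Df$-invariant and is tangent to a smooth foliation of each unstable leaf.

\begin{proposition}\label{step}
If $V\ne E^u$ is regular, then there is a regular $V'\supsetneq V$ such that the cocycle induced by $Df$ on $\E_{V'}/\E_V$ is continuously conjugate to the constant cocycle induced by $A$ on $V'/V$.
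\end{proposition}

This implies the theorem. Indeed, the zero subspace is regular, so finitely many applications of the proposition lead to $E^u$. We argue in the same way with $f^{-1}$ on the stable bundle. Choosing continuous complements in the resulting flags, we get a continuous frame in which $Df$ is block triangular with constant diagonal blocks. The direct sum $A'$ of these blocks has the same eigenvalues as $A$. Rescaling the blocks of the frame by constants makes the off-diagonal terms arbitrarily small.

In the rest of this section we prove Proposition \ref{step}.

\subsection{Transversal charts}
Let $\pi:E^u\to Q=E^u/V$ be the projection. We denote the induced map on $Q$ again by $A$, and fix a Euclidean norm on $Q$ in which $A$ is expanding. Let $\N(x)$ be the orthogonal complement of $\E_V(x)$ in $\E^u(x)$, and let $\exp_x$ be the exponential map of the leaf $\W^u(x)$. When taking limits we identify nearby spaces $\N(x)$ by local orthonormal frames.

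For $\zeta\in\E_V(x)$, project the constant vector field $\zeta$ orthogonally to $\E_V$, and apply the time-one map of this field to $\exp_x\eta$, where $\eta\in\N(x)$. This defines foliation coordinates $(\zeta,\eta)$ on a neighborhood of $x$ in $\W^u(x)$ of uniform size. Let $\xi_x$ be the coordinate $\eta$. It is a submersion to $\N(x)$ whose fibers are plaques of $\E_V$, and it depends continuously on $x$ in the $C^\infty$ topology. We put
$$u_x(\eta)=\pi\big(H(\exp_x\eta)-H(x)\big),\qquad \eta\in\N(x).$$
For $y\in\W^u(x)$ near $x$ we have
\begin{equation}\label{factor}
\pi\big(H(y)-H(x)\big)=u_x(\xi_x(y)).
\end{equation}

Fix a small $\delta>0$, and denote by $B$ the open $\delta$-ball about zero in any $\N(x)$. The map $u_x$ is injective on the closure of $2B$. Indeed, if $u_x(\eta)=u_x(\eta')$, then $H(\exp_x\eta)$ and $H(\exp_x\eta')$ are joined by a short segment parallel to $V$, and $\xi_x$ is constant on the $G$-image of this segment. By invariance of domain, $u_x$ is a homeomorphism of $B$ onto a neighborhood of $0$ in $Q$. We write $g_x=u_x^{-1}$. By compactness, the families $u_x$ and $g_x$ are uniformly equicontinuous, and $u_x(B)$ contains a ball about $0$ of uniform size. As $x'\to x$, we have $u_{x'}\to u_x$ uniformly, and $g_{x'}\to g_x$ uniformly on compact subsets of $u_x(B)$.

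Although $u_x$ is only continuous, the dynamics and the changes of base point are smooth in these charts. For $y\in \W^u(x)$ near $x$, let
$$\phi_x=\xi_x\circ f^{-1}\circ\exp_{fx},\qquad \phi^n_x=\phi_x\circ\dots\circ\phi_{f^{n-1}x},\qquad \theta_{x,y}=\xi_x\circ\exp_y ,$$
where the exponential maps are restricted to $\N$. By \eqref{factor},
\begin{equation}\label{equiv}
u_x\circ\phi_x^n=A^{-n}u_{f^nx}\quad\text{and}\quad u_x\circ\theta_{x,y}=u_y+\pi\big(H(y)-H(x)\big).
\end{equation}
The map $\theta_{x,y}$ is a diffeomorphism near $0$. The derivative $D_0\phi_x$ is the map induced by $Df^{-1}$ on $\E^u/\E_V$. So, for small $\delta$, the maps $\phi_x$ embed $B$ into $\nu B$ with $\|D\phi_x\|\le\nu$, and their derivatives of all orders and $(D\phi_x)^{-1}$ are bounded uniformly in $x$. In particular we have {\em bounded distortion}: the Jacobian of $\phi_x^n$ varies over $B$ by a factor bounded independently of $x$ and $n$.

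\subsection{Generators of translations}
Let $q\in Q$. A $C^2$ vector field $Z$ on an open subset of $B\subset\N(x)$ is a {\em $q$-field at $x$} if its local flow satisfies
$$u_x(Z^t\eta)=u_x(\eta)+tq .$$
Equivalently, $Zu_x=q$ in the sense of distributions. A $q$-field is unique on its domain, since $u_x$ is injective, and it depends linearly on $q$. It vanishes identically if $q=0$ and has no zeros otherwise. The property is preserved under $C^2$ limits with $x$ and $q$ converging. By \eqref{equiv}, if $Z$ is a $q$-field at $x$, then the pullback $(\phi_x^n)^*Z$ is an $A^nq$-field at $f^nx$, and $\theta_{x,y}^*Z$ is a $q$-field at $y$.

We write $\|Z\|_r=\max_{j\le r}\sup_B\|D^jZ\|$ and $|Z|=\sup_{\nu B}|Z(\eta)|$. Note that the second supremum is over a smaller ball.

\begin{lemma}\label{LY}
For every sufficiently large integer $r$ the following hold uniformly in $x$.
\begin{itemize}
\item[(i)] There is $K_r$ such that $\|\phi_x^*Z\|_r\le\frac14\|Z\|_r+K_r|Z|$ for all $C^r$ vector fields $Z$ on $B$.
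\item[(ii)] For each $\e>0$ there is $K_\e$ such that $|Z|\le\e\|Z\|_r+K_\e$ for all $q$-fields $Z$ on $B$ with $|q|\le1$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) We have $\phi_x^*Z=(D\phi_x)^{-1}Z\circ\phi_x$. In its derivatives of order at most $r$, the only term containing $D^rZ$ has norm at most $\sup\|(D\phi_x)^{-1}\|\,\nu^r\|Z\|_r$. This is at most $\frac18\|Z\|_r$ for large $r$. The other terms are bounded by $K\|Z\|_{C^{r-1}(\nu B)}$, which is at most $\frac18\|Z\|_r+K_r|Z|$ by interpolation on $\nu B$.

(ii) We may assume that $\e<(1-\nu)\delta$ and $|Z|>\e\|Z\|_r$. Take $\eta$ in the closure of $\nu B$ with $|Z(\eta)|=|Z|$. On the ball of radius $\e/2$ about $\eta$, the field differs from $Z(\eta)$ by at most $|Z|/2$. Hence the orbit of $\eta$ reaches the boundary of this ball at a time $t\le\e/|Z|$. During this time $u_x$ changes by at most $t$. By equicontinuity of $g_x$, the time $t$ is bounded below by a positive constant depending only on $\e$. This bounds $|Z|$.
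\end{proof}

\subsection{Rescaling at a Lebesgue point}
Let $Q_0$ be the set of $q\in Q$ with $|A^nq|=o(\|A^n|_Q\|)$. By \eqref{jordan}, $Q_0$ is a proper subspace, and $|A^nq|\asymp\|A^n|_Q\|$ for each $q\notin Q_0$.

\begin{lemma}\label{leb}
There is a point $y\in\T^N$ for which one of the following holds.
\begin{itemize}
\item[(a)] The map $u_y$ is $W^{1,1}$ near $0$, and $\int_B\|Du_y\circ\phi_y^n-S\|\to0$ for a linear map $S:\N(y)\to Q$ whose image is not contained in $Q_0$.
\item[(b)] The map $g_y$ is $W^{1,1}$ near $0$, and $\int_\Omega\|Dg_y\circ A^{-n}-S\|\to0$ for an invertible linear map $S:Q\to\N(y)$ and every bounded open $\Omega\subset Q$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix a ball $U\subset Q$ about $0$ with $3U\subset u_z(B)$ for all $z$. Put $U_n(q)=q+A^{-n}U$ and $U_n^*(q)=q+3A^{-n}U$. If $k\ge n$ and $U_k(q')$ meets $U_n(q)$, then $U_k(q')\subset U_n^*(q)$. Therefore the Vitali covering argument proves the Lebesgue differentiation theorem along the sets $U_n(q)$ for any finite measure $\mu$ which satisfies, locally and for large $n$,
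\begin{equation}\label{doubling}
\mu(U_n^*(q))\le K\mu(U_n(q)).
\end{equation}

Suppose that $H\in W^{1,1}$. Approximate $H$ by smooth maps, uniformly and with summable errors in $W^{1,1}$. By absolute continuity of $\W^u$, these maps converge in $W^{1,1}$ on almost every local unstable leaf. So $H$ is $W^{1,1}$ on a neighborhood of some $x$ in $\W^u(x)$, and by \eqref{factor} $u_x$ is $W^{1,1}$ near $0$. Since $u_x$ is an open map, the image of $Du_x(\eta)$ is not contained in $Q_0$ for a set of $\eta$ of positive measure in every neighborhood of $0$.

Let $\mu$ be the image of the Lebesgue measure under $u_x$. For $y=\exp_x\eta$, $q=u_x(\eta)$, and large $n$, equation \eqref{equiv} gives
$$g_x(U_n(q))=\theta_{x,y}\,\phi_y^n\,(g_{f^ny}(U)),$$
and the same formula for $U_n^*(q)$ with $3U$ in place of $U$. The sets $g_z(U)$ contain a fixed ball $B'$ about $0$, and $g_z(3U)\subset B$. So bounded distortion yields \eqref{doubling}. Choose $\eta$ in the above set of positive measure so that $q$ is a Lebesgue point of $Du_x\circ g_x$ for $\mu$, and put $S=Du_x(\eta)D_0\theta_{x,y}$. Using \eqref{equiv} and bounded distortion again, we get $\int_{B'}\|Du_y\circ\phi_y^n-S\|\to0$. As $\phi_z^k(B)\subset B'$ for a fixed $k$ and all $z$, a shift of the index gives (a).

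Suppose that $G\in W^{1,1}$. By Fubini's theorem and Corollary \ref{DG}, for some $z$ the map $v\mapsto G(z+v)$, $v\in E^u$, is $W^{1,1}$ near $0$ with derivative injective almost everywhere. It takes values in the unstable leaf of $x=G(z)$, so this derivative is onto $\E^u$. By \eqref{factor} we have $g_x(\pi v)=\xi_x(G(z+v))$. Hence $g_x$ is $W^{1,1}$ near $0$ and $Dg_x$ is invertible almost everywhere. The Lebesgue measure on $Q$ satisfies \eqref{doubling}. Take a Lebesgue point $q$ of $Dg_x$ at which $Dg_x(q)$ is invertible, and let $y=\exp_xg_x(q)$. Then $g_y=\theta_{x,y}^{-1}\circ g_x(q+\cdot)$ satisfies (b) with $\Omega=U$, and a shift of the index gives it for all bounded $\Omega$.
\end{proof}

\begin{lemma}\label{one}
For every $r$ there are $z\in\T^N$, $q\ne0$, and a $q$-field at $z$ of class $C^r$ on $B$.
\end{lemma}

\begin{proof}
It suffices to obtain a $C^{r-1}$ field for all large $r$. Take $y$ and $S$ from Lemma \ref{leb} and consider the matrix functions $Y_n=(D\phi_y^n)^{-1}$ on $B$. For $e\in\N(y)$, the field $Y_ne$ is the pullback of the constant field $e$ by $\phi_y^n$. Let
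$$a_n=\max_{|e|=1}|Y_ne|\quad\text{and}\quad b_n=\max_{|e|=1}\|Y_ne\|_r .$$
Then $b_n\ge a_n\ge1$, and $b_{n+1}\le\frac14b_n+K_ra_n$ by Lemma \ref{LY}(i). Hence $a_n\ge b_n/(4K_r)$ for infinitely many $n$, as otherwise $b_n$ would tend to zero. Along a subsequence of these $n$ we have $f^ny\to z$ and $Y_n/b_n\to Y$ in $C^{r-1}$, where $Y\not\equiv0$. Below we pass to further subsequences as needed.

In case (a), differentiating \eqref{equiv} we obtain
$$Du_{f^ny}\cdot\frac{Y_n}{b_n}=\frac{A^n}{b_n}\,(Du_y\circ\phi_y^n)=\frac{A^nS}{b_n}+o\Big(\frac{\|A^nS\|}{b_n}\Big)\quad\text{in }L^1(B),$$
since $\|A^nS\|\asymp\|A^n|_Q\|$. Integration by parts shows that the integral of the left side against a fixed test function is bounded. Hence $A^nS/b_n$ is bounded, and we may assume that it converges to some $S_\infty$. In the limit, $(Ye)u_z=S_\infty e$ in the sense of distributions. Thus $Ye$ is an $S_\infty e$-field at $z$ for every $e$.

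In case (b), we differentiate $g_{f^ny}\circ A^n=(\phi_y^n)^{-1}\circ g_y$ and obtain
$$Dg_{f^ny}\cdot\frac{A^n}{b_n}=\Big(\frac{Y_n}{b_n}\circ g_{f^ny}\Big)(Dg_y\circ A^{-n})\ \longrightarrow\ (Y\circ g_z)\,S$$
in $L^1$ on compact subsets of $u_z(B)$. Suppose that $\|A^n|_Q\|/b_n\to\infty$ along a subsequence. Dividing by this quantity, we find in the limit that the distributional derivative of $g_z$ in some direction vanishes. This contradicts injectivity. So we may assume that $A^n/b_n$ converges to a linear map $A_\infty$ of $Q$. Then $\partial_{A_\infty p}\,g_z=(YSp)\circ g_z$ for every $p\in Q$. The right side is continuous, so this holds classically, and $YSp$ is an $A_\infty p$-field at $z$.

In both cases one of these fields is not identically zero, and then its vector $q$ is nonzero.
\end{proof}

\subsection{From one leaf to all leaves}
For $r\ge2$ let $Q_r$ be the set of $q\in Q$ such that at every $z\in\T^N$ there is a $C^r$ $q$-field $Z_z^q$ on $B$, with $\sup_z\|Z^q_z\|_r<\infty$. These sets form a decreasing sequence of $A$-invariant subspaces.

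\begin{lemma}\label{all}
The subspace $Q_\infty=\bigcap_rQ_r$ is nonzero.
\end{lemma}

\begin{proof}
As $Q$ is finite dimensional, it suffices to show that $Q_{r-1}\ne0$ for large $r$. Take a $C^r$ $q$-field $Z$ at a point $x$, with $q\neq0$, from Lemma \ref{one}. For $y$ in a small ball $D\subset\W^u(x)$ about $x$, the $q$-fields $\theta_{x,y}^*Z$ are defined and $C^r$ bounded on a ball of uniform size about $0$. Hence there is $n_0$ such that for $n\ge n_0$ the fields
$$Z_{y,n}=|A^nq|^{-1}\,(\phi_y^n)^*\theta_{x,y}^*Z$$
are defined on all of $B$, and $\sup_{y\in D}\|Z_{y,n_0}\|_r<\infty$. They are $q_n$-fields at $f^ny$ for the unit vectors $q_n=A^nq/|A^nq|$. Since $|A^nq|$ increases, Lemma \ref{LY} with $\e=1/(4K_r)$ gives
$$\|Z_{y,n+1}\|_r\le\tfrac12\|Z_{y,n}\|_r+K .$$
So these fields are $C^r$ bounded uniformly in $y\in D$ and $n\ge n_0$.

Choose a subsequence along which $q_n\to q_\infty$. The sets $H(f^nD)$ contain larger and larger balls in linear unstable leaves, and the projection of $E^u$ is dense in $\T^N$. Hence each $z\in\T^N$ is a limit of points $f^ny_n$ with $y_n\in D$. By the Arzel\`a--Ascoli theorem, a limit of the fields $Z_{y_n,n}$ is a $q_\infty$-field at $z$, with $C^{r-1}$ norm bounded independently of $z$. Thus $0\ne q_\infty\in Q_{r-1}$.
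\end{proof}

\subsection{Proof of Proposition \ref{step}}
Let $V'=\pi^{-1}(Q_\infty)$. For $q\in Q_\infty$, uniqueness and the uniform bounds imply that $Z_x^q$ depends continuously on $x$ in the $C^\infty$ topology. Define $J_x:Q_\infty\to\N(x)$ by $J_xq=Z_x^q(0)$. This map is linear and injective, and
\begin{equation}\label{J}
(D_0\phi_x)^{-1}J_x=J_{fx}A .
\end{equation}
For $y\in\W^u(x)$ near $x$ we have $J_yq=(D_y\xi_x|_{\N(y)})^{-1}Z_x^q(\xi_xy)$. Hence the bundle $\E_{V'}=\E_V\oplus J(Q_\infty)$ is continuous together with all its derivatives along $\W^u$.

The restriction of $g_x$ to a neighborhood of $0$ in $Q_\infty$ satisfies $\partial_qg_x=Z_x^q\circ g_x$, so it is a smooth embedding. By \eqref{factor}, near $x$ the set $G(H(x)+V')$ is the $\xi_x$-preimage of the image of this embedding. So it is a smooth submanifold with tangent space $\E_{V'}(x)$ at $x$. Thus $V'$ is regular, and by \eqref{J} the map $J$ is the required conjugacy. This completes the proof of Proposition \ref{step} and of Theorem \ref{red}. \qed

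\section{Proof of Theorem \ref{cont}}\label{pf cont}

A cocycle which is $C^0$ close to $A'$ has an invariant splitting close to the splitting of $A'$ by moduli of eigenvalues, with nearly the same growth rates \cite{HPS}. Such a splitting is determined by its growth rates. So almost reducibility gives one continuous $Df$-invariant splitting $T\T^N=\E^1\oplus\dots\oplus\E^L$ into trivial bundles, with $\dim\E^i=\dim E^i$, such that
$$\|Df^n|_{\E^i}\|\le K_\e\, e^{n\chi_i+\e|n|}\quad\text{for all $n\in\Z$ and $\e>0$}.$$
The splitting is dominated and hence H\"older, and by approximation we can choose H\"older trivializations of the bundles $\E^i$. Each cocycle $Df|_{\E^i}$ has the single exponent $\chi_i$ at every periodic orbit.

Suppose that $H\in W^{1,1}$. We have $|\det D_pf^n|=1$ whenever $f^np=p$. By the Liv\v sic theorem \cite{KH}, $f$ preserves a probability measure $\mu$ with positive H\"older density. This measure is mixing and has local product structure. Almost everywhere $DH(fx)\,D_xf=A\,DH(x)$, so the image of $DH(x)$ is constant by Lemma \ref{const}. It equals $\R^N$, since otherwise a nonzero linear functional would be constant on the image of the lift of $H$. Thus $DH$ is a $\mu$-measurable conjugacy between $Df$ and $A$. A measurable conjugacy preserves forward and backward Lyapunov exponents of vectors \cite[Lemma 4.4]{KSW23}, so $DH$ maps $\E^i$ to $E^i$ almost everywhere. By Theorem \ref{KSW}, applied for each $i$, the weak derivative $DH$ agrees almost everywhere with a H\"older map to $GL(N,\R)$. Hence $H$ is a $C^{1+\Hol}$ diffeomorphism.

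Suppose that $G\in W^{1,1}$. By Corollary \ref{DG}, $DG$ is a Lebesgue measurable conjugacy between the cocycles $A$ and $Df\circ G$ over $A$. The second cocycle and its splitting $\E^i\circ G$ are H\"older, because $G$ is. The same argument shows that $G$ is a $C^{1+\Hol}$ diffeomorphism. \qed

\section{Linearized conjugacy equation}\label{linearized}

\subsection{Reduction to a linear equation}
In this subsection $0<\a<1$, and $s,t$ are non-integers with
\begin{equation}\label{st}
1+\a\le s<t\le s+\a .
\end{equation}
We assume that $f$ is $C^t$ and that $G$ is a $C^s$ diffeomorphism, and we choose lifts with $G\circ A=f\circ G$. Error terms are uniform for $x$ in the unit cube, which suffices by periodicity. We write $\equiv$ for equality of functions of $y$ up to a polynomial of degree less than $t$ with bounded coefficients and a term $O(|y|^t)$. For functions of at most linear growth, such a relation for $|y|\le1$ extends to all $y\in\R^N$.

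\begin{lemma}\label{taylor}
If $F$ is $C^t$, then $F(G(x+y))\equiv DF(Gx)\,G(x+y)$ for $|y|\le1$. The constants depend on $F$ only through its $C^t$ norm on a fixed ball.
\end{lemma}

\begin{proof}
Let $P(y)$ be the Taylor polynomial of $G$ at $x$, so that $G(x+y)-P(y)=O(|y|^s)$. Both $G(x+y)$ and $P(y)$ are within $K|y|$ of $G(x)$, and $DF$ is $\a$-H\"older. Hence
$$F(G(x+y))=F(P(y))+DF(Gx)\big(G(x+y)-P(y)\big)+O(|y|^{s+\a}).$$
The functions $F\circ P$ and $DF(Gx)P$ are $C^t$ in $y$ with bounded norms, so they are $\equiv0$.
\end{proof}

\begin{proposition}\label{para}
There is a $C^s$ function $w:\T^N\to\R^N$ such that
\begin{equation}\label{w}
\Delta_\delta^\psi w=(DG)^{-1}\Delta_\delta^\psi G+O(\delta^{t})\quad\text{for every }\psi\in\P,
\end{equation}
and $Aw-w\circ A$ is $C^t$.
\end{proposition}

\begin{proof}
Let $M=(DG)^{-1}$, which is $\a$-H\"older. Take a Littlewood--Paley decomposition $\sum_{j\ge0}G_j$ of the periodic part of $G$. For $j\ge1$ the function $G_j$ has frequencies in $2^{j-1}\le|n|\le2^{j+1}$, and $\|G_j\|_{C^0}\le K2^{-js}$. Choose trigonometric polynomials $M_j$ with frequencies in $|n|\le2^{j-2}$ and $\|M_j-M\|_{C^0}\le K2^{-j\a}$. Let
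$$w=\sum_{j\ge1}M_jG_j .$$
The $j$-th term has frequencies in $2^{j-2}\le|n|\le2^{j+2}$. So for small $\delta$ only a bounded number of indices, all with $2^{-j}\asymp\delta$, contribute to $\Delta^\psi_\delta w$ or to $\Delta^\psi_\delta G$. For these indices $\|M_j(x+\delta y)-M(x)\|\le K\delta^\a(1+|y|)$. This gives \eqref{w} with error $O(\delta^{s+\a})$, and then $w\in C^s$ by (F1).

Write $\Delta=\Delta_\delta^\psi$. For any function $u$ we have $\Delta(u\circ A)=(\Delta_\delta^{\psi\circ A^{-1}}u)\circ A$. Therefore \eqref{w}, applied to $\psi\circ A^{-1}$, gives
$$\Delta(w\circ A)=(M\circ A)\,\Delta(G\circ A)+O(\delta^t).$$
Since $\psi$ annihilates polynomials, Lemma \ref{taylor} gives
$$\Delta(G\circ A)=\Delta(f\circ G)=(Df\circ G)\,\Delta G+O(\delta^t).$$
Differentiating the conjugacy equation we get $(M\circ A)(Df\circ G)=AM$. Hence
$$\Delta(w\circ A)=AM\,\Delta G+O(\delta^t)=\Delta(Aw)+O(\delta^t),$$
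and (F1) completes the proof.
\end{proof}

The next lemma is needed only for the statements about Sobolev spaces.

\begin{lemma}\label{sob}
If $H$ or $G$ is in $W^{\tau,1}$, where $0<\tau<t$, then $\hat w(n)=o(|n|^{-\tau})$.
\end{lemma}

\begin{proof}
It suffices to show that $\|\Delta_\delta^\psi G\|_{L^1}=o(\delta^\tau)$ for every $\psi\in\P$. Then the same holds for $w$ by \eqref{w}, and we take $\delta=1/|n|$ and $m_\psi=1$ on the unit sphere. If $G\in W^{\tau,1}$, the required estimate is (F2).

Suppose that $H\in W^{\tau,1}$. Note that $H$ is $C^s$. Let $z=G(x)$ and write $H(z+v)=P(v)+R(v)$, where $P$ is the Taylor polynomial and $\|DR(v)\|\le K|v|^{s-1}$. For $|y|\le1$ put
$$v=G(x+y)-z=DG(x)y+O(|y|^{1+\a}),$$
so that $x+y=P(v)+R(v)$. Lemma \ref{taylor} with $F=P(\cdot-z)$ gives $P(v)\equiv DH(z)\,G(x+y)$. Also,
$$R(v)=R(DG(x)y)+O(|y|^{s+\a})\equiv H(z+DG(x)y).$$
Hence $DH(z)\,G(x+y)+H(z+DG(x)y)\equiv0$, and therefore
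$$|\Delta_\delta^\psi G(x)|\le K\,|\Delta_\delta^{\psi_x}H(z)|+O(\delta^t),\quad\text{where }\ \psi_x=\psi\circ DG(x)^{-1}.$$
Choose $\tilde\psi\in\P$ with $m_{\tilde\psi}=1$ on the supports of all $m_{\psi_x}$. Then $\Delta_\delta^{\psi_x}H=\Delta_\delta^{\psi_x}\Delta_\delta^{\tilde\psi}H$, and $|\psi_x(y)|\le K(1+|y|)^{-N-1}$ uniformly in $x$. Integrating over $x$ and changing the variable to $z$, we obtain
$$\|\Delta_\delta^\psi G\|_{L^1}\le K\|\Delta_\delta^{\tilde\psi}H\|_{L^1}+O(\delta^t)=o(\delta^\tau). \qedhere$$
\end{proof}

\subsection{Regularity of solutions of the linear equation}

\begin{proposition}\label{lin}
Let $1\le\tau<t$, where $t$ is neither an integer nor a ratio $\chi_i/\chi_j$, and suppose that $\Sigma(A)\cap(\tau,t]=\emptyset$. Let $w:\T^N\to\R^N$ be a continuous function with $\hat w(n)=o(|n|^{-\tau})$. If $\Psi=Aw-w\circ A$ is $C^t$, then $w$ is $C^t$.
\end{proposition}

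\begin{proof}
Projecting the equation, we may assume that $w$ and $\Psi$ take values in one subspace $E^i$. Since $A^{-1}w-w\circ A^{-1}=-A^{-1}\Psi\circ A^{-1}$ and $\Sigma(A^{-1})=\Sigma(A)$, we may also assume that $\chi_i>0$. Fix an integer $m>t$. By (F3) it suffices to prove that $\|\nabla_yw\|_{C^0}\le K|y|^t$ for all $y\in E^j$ and all $j$. For such $y$ and all $k\in\Z$, (F3) also gives
\begin{equation}\label{diff}
\|\nabla_y(\Psi\circ A^k)\|_{C^0}=\|\nabla_{A^ky}\Psi\|_{C^0}\le K\|A_j^k\|^t\,|y|^t .
\end{equation}

If $t\chi_j<\chi_i$, we use the formula $w=\sum_{k\ge0}A_i^{-k-1}\Psi\circ A^k$. The required bound follows from \eqref{diff}, since $\sum_k\|A_i^{-k-1}\|\,\|A_j^k\|^t<\infty$.

If $t\chi_j>\chi_i$, we use the identity
$$w=A_i^k\,w\circ A^{-k}-\sum_{l=1}^kA_i^{l-1}\Psi\circ A^{-l}.$$
By \eqref{diff}, after applying $\nabla_y$ the sum converges uniformly to a function bounded by $K|y|^t$. So it remains to show that each Fourier coefficient of $\nabla_y(A_i^k\,w\circ A^{-k})$ tends to zero as $k\to\infty$. The coefficient at $n$ equals
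$$(e^{2\pi i\,n\cdot y}-1)^m\,c_k,\quad\text{where }\ c_k=A_i^k\,\hat w(n_k)\ \text{ and }\ n_k=(A^\top)^kn .$$
Thus we may assume that $n\cdot y\ne0$, and we have to show that $c_k\to0$.

The minimal polynomial of the integer vector $n$ under $A^\top$ is rational. So \eqref{jordan} gives $|n_k|\asymp k^ae^{\kappa k}$, where $\kappa=\chi^+(p)$ for some irreducible factor $p$. Since $n_k\cdot A^{-k}y=n\cdot y\ne0$, we have $\kappa\ge\chi_j$, and hence $\chi_i/\kappa<t$. This ratio is either at most one or belongs to $\Sigma(A)$. In both cases it is at most $\tau$, and so
\begin{equation}\label{small}
\hat w(n_k)=o(e^{-\tau\kappa k})=o(e^{-\chi_ik}).
\end{equation}
The equation for $w$ gives $c_k-c_{k-1}=A_i^{k-1}\hat\Psi(n_k)$, and $|\hat\Psi(n_k)|\le Ke^{-t\kappa k}$ with $t\kappa>\chi_i$. Hence $c_k$ converges exponentially fast to a vector $c$ in the complexification of $E^i$. By \eqref{small},
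$$A_i^{-k}c=\hat w(n_k)+A_i^{-k}(c-c_k)=o(e^{-\chi_ik}).$$
By \eqref{jordan} this is possible only if $c=0$.
\end{proof}

\section{Proofs of Theorems \ref{boot} and \ref{main}}\label{pf main}

\subsection{Proof of Theorem \ref{boot}}
Since $H$ is a $C^1$ diffeomorphism, $f$ is Anosov and $DH$ conjugates $Df$ to $A$. Theorem \ref{cont} yields $s_*:=s(H)>1$, and $s(G)=s_*$ by the inverse function theorem. Fix $\a\in(0,1)$ with $1+\a<\min\{s_*,r\}$.

(i) Let $s_*<r$. Choose non-integers $s<s_*<t<r$ satisfying \eqref{st} so that $t$ is not a ratio $\chi_i/\chi_j$ and $\Sigma(A)\cap[s,t]\subset\{s_*\}$. Let $w\in C^s$ be given by Proposition \ref{para}.

If $s_*\notin\Sigma(A)$, then Proposition \ref{lin} applies with $\tau$ slightly less than $s$. If $H$ or $G$ is in $W^{s_*,1}$, then it applies with $\tau=s_*$ by Lemma \ref{sob}. In either case $w\in C^t$. Then \eqref{w} gives $\Delta_\delta^\psi G=O(\delta^t)$ for every $\psi\in\P$, so $G\in C^t$. This contradicts $t>s_*$.

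(ii) For $r=\infty$ there is nothing to prove. Otherwise take $t=r$, which is not in $\Sigma(A)$, and take $\tau<s<r$ close to $r$ with $s$ a non-integer. The same argument shows that $G$, and hence $H$, is $C^r$. \qed

\subsection{Proof of Theorem \ref{main}}
(i) The first statement follows from Theorem \ref{weak} and Theorem \ref{boot}(i). The second follows from them as well, since $W^{\sigma(A),1}\subset W^{s,1}$ for $1\le s\le\sigma(A)$.

(ii) We adapt the construction of \cite{L92}. Replacing $A$ by $A^{-1}$ if necessary, consider an element $\chi_i/\kappa>1$ with $\kappa=\chi^+(p)$. Choose $0\ne n\in\Z^N$ with $p(A^\top)n=0$, and choose $0\ne v\in E^i$. Since $p(A)$ is invertible on $E^i$, all vectors $n_k=(A^\top)^kn$ are orthogonal to $E^i$. For small $\e>0$ let
$$f(x)=Ax+\e\cos(2\pi n\cdot x)\,v,\qquad h(x)=\e\sum_{k\ge0}\cos(2\pi n_k\cdot x)\,A^{-k-1}v .$$
As $n_k\cdot f(x)=n_{k+1}\cdot x$, the map $H=\Id+h$ satisfies \eqref{conj}. Its inverse is $\Id-h$, because $h$ takes values in $E^i$ and is constant along $E^i$. We have $|n_k|\asymp e^{\kappa k}$ and $|A^{-k-1}v|=e^{-\chi_ik+o(k)}$. So the series converges in $C^s$ for $s<\chi_i/\kappa$, while its Fourier coefficients show that $h\notin C^s$ for $s>\chi_i/\kappa$.

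(iii) If $\sigma(A)>1$, we use the example from (ii) with $s(H)=\sigma(A)$. Otherwise $s<1$, and we can choose a norm on $\R^N$ with $\|A\|^s\|A_L^{-1}\|<1$. Take $v\in E^L$ and $n\in\Z^N$ with $n\cdot v\ne0$, and let $f=A+\e R$, where $R(x)=\sin(2\pi n\cdot x)\,v$. Then $H=\Id+h$ and $G=\Id+g$, where $h$ and $g$ are the fixed points of the contractions
$$h\mapsto A_L^{-1}(h\circ f+\e R)\quad\text{and}\quad g\mapsto A_L^{-1}\big(g\circ A-\e R\circ(\Id+g)\big)$$
of $C^0(\T^N,E^L)$. For small $\e>0$, both contractions preserve the closed set of functions with $s$-H\"older constant at most one. So $H$ and $G$ are $C^s$. However, $f(0)=0$ and the trace of $D_0f$ differs from that of $A$. Hence $H$ is not a $C^1$ diffeomorphism. \qed

\end{document}
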